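\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{definition}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\hor}{\mathrm{hor}}
\newcommand{\ver}{\mathrm{ver}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Mat}{Mat}

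\title{Einstein manifolds are dense in positive Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed Riemannian manifold of positive Ricci curvature is a Gromov-Hausdorff limit of closed Einstein manifolds of positive scalar curvature and growing dimension. The Einstein constant can be taken to be a universal fraction of the lower Ricci bound. We also prove that every such manifold is a Riemannian factor of a limit of Einstein manifolds of a fixed dimension, and that limits of this kind include an open set of metrics on a sphere.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Foreword}

A basic problem in the theory of Ricci curvature is to decide which spaces occur as Gromov-Hausdorff limits. For Einstein manifolds one expects a very restrictive answer, since the metric solves a determined elliptic equation rather than an inequality. In the absence of collapsing this expectation is correct, and a smooth limit is again Einstein \cite{And,CC}. The purpose of this paper is to show that, for positive Einstein constant and with no restriction on the dimension, the equation imposes no more on the limit than positivity of the Ricci curvature does.

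There are three conclusions:
\begin{enumerate}[(i)]
\item Closed Einstein manifolds of positive scalar curvature have the same Gromov-Hausdorff closure as closed manifolds of positive Ricci curvature.
\item Every closed manifold of positive Ricci curvature is a Riemannian factor of a limit of closed Einstein manifolds of fixed dimension.
\item Even in a fixed dimension, smooth limits of closed Einstein manifolds need not satisfy any equation.
\end{enumerate}

Manifolds are given their normalised volume measures, and limits are in the measured Gromov-Hausdorff sense. Our main result is the following.

\begin{theorem}[Density]\label{thm:main}
Every closed Riemannian manifold $B$ with $\Ric\ge 13$ is a limit of closed Einstein manifolds $(M_i,g_i)$ with $\Ric(g_i)=g_i$.
\end{theorem}

Conclusion (i) follows by scaling. The limiting measure can also be prescribed.

\begin{corollary}[Weighted manifolds]\label{cor:weighted}
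If $B$ is closed and $f\in C^\infty(B)$ satisfies $\Ric+\Hess f\ge 13$, then $B$, with the probability measure proportional to $e^{-f}dv$, is a limit of closed Einstein manifolds with $\Ric(g_i)=g_i$.
\end{corollary}

\begin{center}
*
\end{center}

In our proof of Theorem \ref{thm:main} the dimension of $M_i$ tends to infinity. We deduce it by two applications of the next statement, in which the dimension is constant.

\begin{theorem}[Limits in fixed dimension]\label{thm:product}
Let $\kappa\ge13$ be an odd integer, and let $B$ be either a point or a closed manifold with $\Ric>\kappa$. There is an $m_0$, equal to $30$ when $B$ is a point, with the following property. Let $F$ be a closed manifold with $\Ric=\kappa$ and $\dim F\ge m_0$, and set $K=\dim B+\dim F$. Then the Riemannian product $B\times F$ is a limit of closed Einstein manifolds with
$$\Ric(g_i)=g_i,\qquad \dim M_i=\kappa(K-2)+2.$$
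The same holds for every metric in a $C^\infty$-open set of metrics on $B\times F$ whose closure contains the product metric.
\end{theorem}

For example, a non-empty open set of Riemannian metrics on $S^{30}$ consists of limits of closed Einstein manifolds of dimension $366$. Most of these metrics are nowhere real analytic.

\begin{center}
*
\end{center}

We outline the construction. A family of flat tori over a manifold $(Y^K,\gamma)$ is described by a map $G$ from $Y$ to the space of inner products on $\R^N$. On the total space, the Einstein equation asks that $\Ric\gamma$ be a multiple of $\gamma$ plus the tensor induced by $G$, and Nash's theorem suggests that the latter is arbitrary. The difficulty is that $G$ must solve an equation of its own, which has no solutions on a closed manifold.

We supply a source term for this equation by removing many small balls from $Y$ and closing off each with a Riemannian Schwarzschild metric, in which one circle of the torus shrinks to a point. Each such \emph{bolt} is subject to a force, which we cancel by adjusting the direction of its circle. The directions obtained are in general irrational, so do not yet define a manifold. To make them rational we need the solution to be non-degenerate, and we arrange this by inserting finitely many further, much smaller, bolts.

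\subsection{Comparison with other work}

For the theory of limits under a lower Ricci bound, and the problem of describing them, we refer to Cheeger-Colding \cite{CC} and Naber's survey \cite{Nab}. With only a lower bound there is a great deal of flexibility. Lott obtains weighted manifolds as limits of warped products \cite{Lot03}, a construction we use for Corollary \ref{cor:weighted}, and Hupp-Naber-Wang obtain limits with no manifold points by performing surgery on a dense set \cite{HNW}.

The general results for Einstein manifolds point towards rigidity. Non-collapsed limits are Einstein away from codimension four \cite{CN}, Cheeger-Tian prove curvature estimates for collapsing Einstein four-manifolds of bounded Euler characteristic \cite{CT}, and where the curvature stays bounded a collapsed limit solves a dimensionally reduced Einstein equation \cite{NT,Lot20}. Examples of collapse include the torus bundles of Wang-Ziller \cite{WZ} and the K3 surfaces of Gross-Wilson and Foscolo \cite{GW,Fos}. Closest to the present paper are the recent constructions, by Li-Sun and by Ozuch, of positive Einstein metrics on infinitely many four-manifolds \cite{LS,Oz}. Li-Sun pass through moduli spaces of conical metrics, which play a similar role to our irrational directions, and Ozuch identifies explicit collapsed limits of dimensions one and two. All of these constructions produce particular limits, whereas here the limit is prescribed.

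That many small black holes behave like dust is a familiar idea in relativity, see Korzy\'nski \cite{Kor} for initial data. Its linear prototype is the homogenisation theorem of Cioranescu-Murat \cite{CM}. The gluing of a single small black hole into a spacetime is studied by Hintz \cite{Hin}, and the method by which we compute the force on a bolt goes back to Einstein-Infeld-Hoffmann \cite{EIH}. Lemma \ref{lem:schw} is a form of the perturbative uniqueness of the Schwarzschild metric, for which see Kodama \cite{Kod}. We prove it by linearising the cylindrical ansatz of Agostiniani-Mazzieri \cite{AM}.

\subsection{Notation}

Manifolds are connected. We write $\delta=-\dv$, so that $\delta^*X=\frac12L_Xg$. In dimension $n$ we set
$$E_0(g)=\Ric-\tfrac12\Scal\cdot g,\qquad E(g)=E_0(g)+\tfrac{n-2}{2}g.$$
Both are divergence free, and from Section \ref{sec:bolts} onwards ``Einstein'' means $E(g)=0$, that is $\Ric=g$. A prime on $E$, $E_0$ or $\Ric$ denotes the linearisation. We use the divergence gauge of Berger-Ebin \cite{BE}: the operator $E'+\delta^*\delta$ is elliptic, and is formally self-adjoint at an Einstein metric. The H\"older exponent is $\alpha=1/4$, and $C^{-1,\alpha}$ consists of sums of $C^{0,\alpha}$ tensors and their first derivatives. We use several times that if a sequence of maps between Banach spaces tends uniformly to zero on a ball of fixed radius, with bounded second derivatives, then the first derivatives tend to zero on any smaller ball.

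\section{Invariant metrics and bolts}\label{sec:bolts}

\subsection{Labelled manifolds}

Fix $K\ge 6$ and $N\geq 2$, and set
$$n=K+N,\qquad \kappa=1+\frac{N}{K-2}.$$
We consider tensors on the product of a $K$-manifold with $\R^N$ that are invariant under translations of $\theta\in\R^N$ and under $\theta\mapsto-\theta$. Unless stated otherwise all tensors are of this kind. Thus vector fields and one-forms are horizontal, and a symmetric two-tensor is the sum of a horizontal and a vertical part. A metric has the form $g=\gamma+G$, where $G$ is a function with values in inner products on $\R^N$. With $\varphi=\frac12\log\det G$ we have
\begin{equation}\label{eq:ricci}
\begin{aligned}
\Ric(g)_{\hor}&=\Ric\gamma-\Hess\varphi-\tfrac14\tr(G^{-1}dG\otimes G^{-1}dG),\\
G^{-1}\Ric(g)_{\ver}&=-\tfrac12e^{-\varphi}\dv_\gamma(e^{\varphi}G^{-1}dG).
\end{aligned}
\end{equation}

\begin{definition}
A \emph{labelled manifold} is a compact $K$-manifold $\Sigma$, whose boundary is a possibly empty union of spheres $\partial_j$, together with \emph{labels} $\xi_j\in\R^N\setminus 0$. Over a collar of $\partial_j$, divide $\R^N$ by $\Z\xi_j$ and collapse the circles in the direction $\xi_j$ that lie over $\partial_j$. The result is a manifold $D^2\times\partial_j\times\R^{N-1}$, called a \emph{bolt chart}. A tensor on $\Sigma$ means an invariant tensor on $\mathring\Sigma\times\R^N$ which extends over the bolt charts, and its regularity is measured in these charts. The \emph{quotient} of a metric $g$ is $(\Sigma,\gamma)$, with the normalisation of the measure $dv_g:=e^\varphi dv_\gamma$.
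\end{definition}

Integrals are over $\Sigma$ with respect to $dv_g$. Integration by parts has no boundary terms, and since finitely many charts suffice modulo translation, elliptic theory is the same as on a closed manifold. An Einstein metric of class $C^{2,\alpha}$ is analytic in harmonic coordinates \cite{DK}, and we use this atlas, which is preserved by the symmetries.

To compare labels $\xi$ near given labels $\xi^0$, choose a smooth family of maps $P_\xi:\Sigma\to GL_N(\R)$, equal to the identity for $\xi=\xi^0$ and outside small collars, and equal near $\partial_j$ to a constant matrix taking $\xi_j$ to $\xi^0_j$. Pulling back vertical parts by $P_\xi$ identifies the spaces of tensors. Then $E$ becomes an operator on a fixed space depending smoothly on $\xi$, and we write $\partial_\xi E$ for its derivative in $\xi$. At an Einstein metric the image of $\partial_\xi E$ is divergence free.

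\begin{lemma}[Closing up]\label{lem:close}
Suppose that for every $\xi$ in a non-empty open set of labels, $\Sigma$ carries an Einstein metric $\gamma_\xi+G_\xi$, with $G_\xi$ uniformly bounded. Then there are closed Einstein $n$-manifolds arbitrarily close to the set of quotients of these metrics.
\end{lemma}

\begin{proof}
Primitive vectors have positive density in $\Z^N$, so for large $q$ the open set contains a $\xi$ with every $\xi_j$ primitive in $q^{-1}\Z^N$. Dividing by this lattice and adding the bolt charts gives a smooth closed manifold. It has an isometric torus action, with orbit space $\Sigma$ and orbits of diameter $O(1/q)$.
\end{proof}

\subsection{The Schwarzschild metric}

Let $e=e_\hor+e_\ver$ be a constant metric on $\R^K\times\R^N$, let $\zeta\in\R^N\setminus0$, and write $e_\ver=\nu^2+e^\perp$ where $\nu$ is the unit covector dual to $\zeta$. The metric
$$s=(1+u)^{\frac4{K-2}}e_\hor+\Big(\frac{1-u}{1+u}\Big)^2\nu^2+e^\perp,\qquad u=(a/|x|)^{K-2},\quad |x|\ge a,$$
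is Ricci flat. It is smooth with label $\zeta$ when $a/|\zeta|$ is a certain dimensional constant, as we assume. We have $s=e+H+O(r^{4-2K})$, where $r=|x|$ and
$$H=4u\Big(\frac{e_\hor}{K-2}-\nu^2\Big).$$
Let $\tilde H$ be obtained by replacing $u$ with a smooth radial function that agrees with it outside a small ball. Then $\dv\tilde H=\frac12d\tr\tilde H$, so $\Ric'\tilde H=-\frac12\Delta\tilde H$. Therefore $E_0'\tilde H$ is supported in the small ball, and
\begin{equation}\label{eq:T}
\int_{\R^K}E_0'\tilde H\,dv_{e_\hor}=T_\zeta(e_\ver):=-c_K|\zeta|^{K-2}\Big(\nu^2+\frac{e_\ver}{K-2}\Big)
\end{equation}
with $c_K>0$. This tensor is vertical, and is a gradient: we have
\begin{equation}\label{eq:W}
\langle T_\zeta(G),v\rangle\sqrt{\det G}=-DW_\zeta(G)v_\ver,\qquad W_\zeta(G):=\tfrac{2c_K}{K-2}\,\Gamma(\zeta,\zeta)^{\frac{K-2}2},
\end{equation}
where $\Gamma:=(\det G)^{1/(K-2)}G$.

Fix a cutoff function $\chi$, vanishing near the bolt and equal to one for large $r$, and set $X_i=\chi\,\partial/\partial x^i$. Let $C^{j,\alpha}_b$ be the scale invariant H\"older space of tensors of size $O(r^b)$. Invariant tensors are functions of $K$ variables, so by the standard theory \cite{LM}
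$$\cL=E_0'+\delta^*\delta:C^{2,\alpha}_{3-K}\to C^{0,\alpha}_{1-K}$$
is Fredholm. The elements of its kernel are $O(r^{2-K})$, and its image is the annihilator of its kernel.

\begin{lemma}\label{lem:schw}
If $z\in\ker\cL$ is orthogonal to $\delta^*X_1,\dots,\delta^*X_K$, then $z=0$.
\end{lemma}

\begin{proof}
Taking the divergence of $\cL z=0$ and integrating by parts shows that $\delta z$ is a decaying Killing field, so is zero. Then $\Ric'z=0$, and $\tr z$ is harmonic, so is also zero. Thus $z$ solves the Lichnerowicz equation. Its contractions with the flat directions are killed by $\nabla^*\nabla$, and vanish by the maximum principle. Hence $z$ is a linearised Ricci flat deformation of the static metric $\gamma+V^2\nu^2$, where $V=(1-u)/(1+u)$, through static metrics.

Following \cite{AM}, put $\bar\gamma=(1-V^2)^{2/(K-2)}\gamma$ and $f=\log\frac{1+V}{1-V}$. In terms of $\bar\gamma$ the static equations are
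\begin{equation}\label{eq:cyl}
\Delta f=0,\qquad \Ric-\coth f\,\Hess f+\frac{df^2-|df|^2\bar\gamma}{K-2}=0.
\end{equation}
After a constant rescaling, Schwarzschild is the round half-cylinder $dt^2+q$ with $f=t$. The variation $(\dot{\bar\gamma},\dot f)$ given by $z$ is bounded with all its derivatives, and extends smoothly across $t=0$ by reflection, with $\dot f$ odd.

Bochner's formula gives $\Delta|df|^2=2|\Hess f|^2+\coth f\,\langle d|df|^2,df\rangle$. So the variation $w$ of $|df|^2$ is a bounded even solution of
$$w_{tt}-\coth t\,w_t+\Delta_qw=0.$$
It vanishes at $t=0$, where $|df|$ is determined by the label. Its spherical harmonic components satisfy $(w_t/\sinh t)_t=\mu w/\sinh t$ with $\mu\ge0$. A non-zero solution vanishing at $t=0$ begins with a non-zero multiple of $t^2$, and so grows exponentially. Hence $w=0$.

Subtract the Lie derivative along a vector field $X$ with $X(t)=\dot f$, whose tangential part is found by integrating from $t=0$ so as to remove the mixed terms. Then $X=O(1+t)$, and since $w=0$ what remains is a variation $h(t)$ of $q$ alone. By \eqref{eq:cyl}, $h_t$ is trace free and divergence free, and
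$$h_{tt}+\coth t\,h_t=2Ph,\qquad P=\Ric_q'-\tfrac1{K-2}.$$
The operator $P$ preserves the transverse traceless tensors on the round sphere and their orthogonal complement, and is positive on the former. The transverse traceless part of $h$ would therefore grow exponentially unless it vanished. So $h$ is independent of $t$ and $Ph=0$. By the infinitesimal rigidity of the round sphere \cite[Chapter 12]{Bes}, $h$ is a Lie derivative.

We have shown that $z=L_Xs$ for some $X$ of size $O(r\log r)$, with corresponding bounds on derivatives. From $\nabla^2X=\Rm*X+\nabla z$ we obtain $X=Mx+b+O(r^{3-K}\log r)$, and $M$ is skew as $z$ decays. Rotations are isometries of $s$, and the remainder decays fast enough for its Lie derivative to be orthogonal to the divergence free tensor $z$. Thus $\|z\|^2_{L^2}=2\sum b_i\int\langle z,\delta^*X_i\rangle=0$.
\end{proof}

\subsection{Inserting a bolt}

Let $g_0$ be a smooth metric on a labelled manifold, not necessarily Einstein. For a small tensor $h$ write
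$$g_h=g_0+h=\gamma_h+G_h,\qquad \Phi(h)=E(g_h)+\delta^*_{g_h}\delta_{g_0}h.$$
For small $\ell>0$ we use the norms and scales
$$\|h\|_\ell=\|h\|_{C^{1,\alpha}}+\ell\|h\|_{C^{2,\alpha}},\qquad \|v\|'_\ell=\|v\|_{C^{-1,\alpha}}+\ell\|v\|_{C^{0,\alpha}},$$
$$\varepsilon=\ell^{\frac K{K-2}}\ \ll\ R=\ell^{\frac K{K-1}}\ \ll\ \ell.$$
As $\Phi$ is quasilinear, it is smooth from $\|\cdot\|_\ell$ to $\|\cdot\|_\ell'$ on a small ball, with bounds independent of $\ell$. Fix coordinates centred at an interior point $x$, and let $B_r$ denote coordinate balls.

\begin{proposition}[Insertion]\label{prop:insert}
Let $\zeta_0\ne0$. There is a $c_0>0$ such that for small $\ell$, whenever $\|h\|_\ell<c_0$ and $|\zeta-\zeta_0|<c_0$, there is a metric $g$ on the labelled manifold obtained by removing a ball of radius $O(\varepsilon)$ about $x$ and giving it the label $\varepsilon\zeta$, satisfying
\begin{equation}\label{eq:insert}
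E(g)+\delta_g^*\omega-\sum_{i=1}^Kc_i\psi_i=\chi(\cdot/\varepsilon)\,\Phi(h)-\sigma.
\end{equation}
Here $g=g_h$ and $\omega=\delta_{g_0}h$ outside $B_\ell$, the $c_i$ are constants, the $\psi_i$ are supported in $B_{R}$, and $\sigma$ is supported in $\bar B_\ell\setminus B_{\ell/2}$. Moreover, as $\ell\to0$:
\begin{enumerate}[(i)]
\item $\|\sigma\|_{C^0}+\ell^\alpha\|\sigma\|_{C^{0,\alpha}}\le C$, and for any tensor $v$
$$\int\langle\sigma,v\rangle dv_{g_h}=-\ell^K\big(DW_\zeta(G_h(x))v_\ver(x)+O(\ell)\|v\|_{C^1}\big).$$
\item The \emph{force} $\cF_i:=-2\ell^{-K}\int\langle E(g),\psi_i\rangle dv_g$ equals $\partial_i(W_\zeta\circ G_h)(x)+o(1)$.
\item Everything depends smoothly on $(h,\zeta)$. The first two derivatives of $\cF$, and of $\sigma$ in the norm of (i), are bounded independently of $\ell$.
\item For large fixed $L$ we have $|g-g_h|\le CL^{2-K}+o(1)$ outside $B_{L\varepsilon}$, while inside $B_{L\varepsilon}$ the metric $g$ is uniformly equivalent to a Schwarzschild metric with label $\varepsilon\zeta$.
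\end{enumerate}
The estimates are uniform as $g_0$, $\zeta_0$, $x$ and the coordinates vary in compact families, and the construction is continuous under small changes of $g_0$.
\end{proposition}

\begin{proof}
Let $e=g_h(x)$, and let $s$ be the Schwarzschild metric determined by $(e,\zeta)$. Using diffeomorphisms and changes of label supported where $\chi=0$, we regard these metrics as a smooth family on a fixed space. Let $\eta_r$ be the dilates of a radial cutoff function, equal to one on $B_{r/2}$ and supported in $B_r$.

\emph{Step 1.} Take $\varepsilon$ as the unit of length, so that the zeroth order term in $E$ is multiplied by $\varepsilon^2$. Set $b=g_h-e$ and $\omega_0=\delta_{g_0}h$. On $\{r\le2\ell/\varepsilon\}$, the bound on $\|h\|_\ell$ gives $b=O(\varepsilon r)$ and $\omega_0=O(\varepsilon)$ in the scale invariant $C^{2,\alpha}$ and $C^{1,\alpha}$ norms respectively. For $z\in C^{2,\alpha}_{3-K}$ put
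$$\tilde g=s+\chi b+z,\qquad\tilde\omega=\chi\omega_0+\delta_sz,\qquad\psi_i=\tfrac12\eta_{R/\varepsilon}L_{X_i}\tilde g,$$
and define $\mathcal N$ by $E(\tilde g)+\delta^*_{\tilde g}\tilde\omega-\chi\Phi(h)=\cL z+\mathcal N(z)$. We solve
\begin{equation}\label{eq:local}
\cL z+\eta_{2\ell/\varepsilon}\,\mathcal N(z)=\sum c_i\psi_i
\end{equation}
for $(z,c)$ on the whole Schwarzschild space.

Where $\chi=1$, the expression $E_0(s+b)-E_0(e+b)$ is bounded by products of $s-e$ and $b$ carrying two derivatives in total, since $E_0(s)=E_0(e)=0$. So it is $O(\varepsilon r^{1-K})$. The same bound holds for the gauge term and the zeroth order term, and on the remaining compact set every term is $O(\varepsilon)$. Thus $\eta_{2\ell/\varepsilon}\mathcal N(0)$ has norm $O(\varepsilon)$ in $C^{0,\alpha}_{1-K}$. As $\varepsilon r\le2\ell$, the derivative of $\eta_{2\ell/\varepsilon}\mathcal N$ has norm $O(\ell+\|z\|)$.

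On the support of $\psi_i$ we have $\varepsilon\le Cr^{1-K}$, by the choice of $R$. So at $z=0$ the $\psi_i$ are bounded in $C^{0,\alpha}_{1-K}$, and they converge locally to $\delta_s^*X_i$. By dominated convergence and Lemma \ref{lem:schw}, the operator $(z,c)\mapsto\cL z-\sum c_i\psi_i|_{z=0}$ is uniformly invertible on a closed subspace, which can be chosen independently of $(h,\zeta)$ if $c_0$ is small. The remaining term $c_i\eta_{R/\varepsilon}L_{X_i}z$ has norm at most $C|c|\|z\|R/\varepsilon$. After the substitution $(z,c)=\varepsilon(z',c')$, equation \eqref{eq:local} is therefore an $O(\ell)$ perturbation of a uniformly invertible linear equation with bounded data. The same estimates hold for derivatives with respect to $(e,\zeta,b,\omega_0)$. The implicit function theorem gives a solution with $\|z\|+|c|\le C\varepsilon$, and likewise for its derivatives in $(h,\zeta)$.

\emph{Step 2.} Return to the original units, in which $z=O(r(\varepsilon/r)^{K-2})$. Let $(g,\omega)=(\tilde g,\tilde\omega)$ on $B_{\ell/2}$, and elsewhere
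$$g=g_h+\eta_\ell(\tilde g-g_h),\qquad\omega=\omega_0+\eta_\ell(\tilde\omega-\omega_0).$$
This gives (iv). Defining $\sigma$ by \eqref{eq:insert}, it has the stated support. After dilating this annulus to unit size, $\tilde g-g_h=\ell^2H+O(\ell^3)$ and $z=O(\ell^3)$ in $C^{2,\alpha}$. Hence the components of $\sigma$ are those of $-E_0'(\eta_1H)+O(\ell)$. The integral of $E_0'(\eta_1\tilde H)$ over $\R^K$ is zero, so (i) follows from \eqref{eq:T} and \eqref{eq:W}.

\emph{Step 3.} Since $E(g)$ is divergence free,
$$\int\langle E(g),\psi_i\rangle dv_g=-\int E(g)(\nabla\eta_R,\partial_i)\,dv_g,$$
and the right hand side involves only the annulus $B_R\setminus B_{R/2}$. Dilate this to unit size. As $(\varepsilon/R)^{K-2}=R$, there we have
$$g=e+R\big(H+H_1+o(1)\big)\quad\text{in }C^{2,\alpha},$$
where $H_1$ is the linear term in the Taylor expansion of $g_h$ at $x$. Extend $g$ to a metric $\check g=e+R(\tilde H+H_1+o(1))$ on the whole ball, applying a fixed linear extension operator to the error. Reversing the integration by parts for $\check g$ gives
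\begin{align*}
\int\langle E(g),\psi_i\rangle dv_g&=\frac12\int\eta_R\langle E(\check g),\partial_i\check g\rangle dv_{\check g}\\
&=\frac{R^{K-1}}2\Big(\int\langle E_0'\tilde H,\partial_i\tilde H+\partial_iH_1\rangle dv_e+o(1)\Big).
\end{align*}
The term in $\partial_i\tilde H$ is odd, and $R^{K-1}=\ell^K$, so (ii) follows from \eqref{eq:T} and \eqref{eq:W}. These formulae, and those of Step 2, express $\cF$ and $\sigma$ as uniformly smooth functions of the rescaled data, which proves (iii).
\end{proof}

\begin{remark}\label{rmk:orth}
Suppose we insert bolts in disjoint balls, that $\Phi(h)=\sum_j\sigma_j$, and that every force vanishes. By \eqref{eq:insert}, $E(g)$ is the sum of $-\delta_g^*\omega$ and a combination of the $\psi_i$. It is also orthogonal to each of these, so $g$ is Einstein. More generally, suppose $\Phi(h)=\sum\sigma_j+v$ with $v$ supported away from the balls and divergence free for $g_h$. The same argument applied to $E(g)-v$ shows that $E(g)=v$.
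\end{remark}

\section{Admissible maps}

\subsection{Systems of quadrics}

The vanishing of the force is, to leading order, a system of $K$ quadratic equations in $\zeta$. We call a common zero of a collection of quadratic forms \emph{regular} if their differentials there are independent.

\begin{lemma}\label{lem:quadrics}
Suppose every non-trivial complex combination of the real quadratic forms $Q_1,\dots,Q_m$ has rank at least $2m+1$. Then they generate a prime ideal of $\C[\zeta_1,\dots,\zeta_N]$, and the regular zeros are dense in its zero set. If there is a real regular zero, then the real regular zeros are Zariski dense.
\end{lemma}

\begin{proof}
The differentials are dependent only on the union of the kernels of the non-trivial combinations. This has dimension at most $(m-1)+(N-2m-1)=N-m-2$, while each component of the zero scheme has dimension at least $N-m$. So the zero scheme is a complete intersection that is regular in codimension one, and hence is normal. It is a cone, so is connected and therefore integral. Near a real regular zero the real points form a totally real submanifold of maximal dimension, which gives the last claim.
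\end{proof}

\subsection{Definition and existence}

Let $(Y,\gamma)$ be a closed Riemannian $K$-manifold, and let $A:Y\to\Mat_p(\R)$ be smooth. Set $N=2p$ and
$$g_0=\gamma+G,\qquad G=U^TU,\qquad U=\begin{pmatrix}1&A\\0&1\end{pmatrix}.$$
Then $\det G=1$. Write $A_i$ for the derivatives of $A$ in an orthonormal frame. In the orthonormal basis of $\R^N$ determined by $U$, the derivatives of $G$ are
$$Q_i=\begin{pmatrix}0&A_i\\A_i^T&0\end{pmatrix},$$
and \eqref{eq:ricci} gives $\Ric(g_0)_\hor=\Ric\gamma-\frac12\langle dA,dA\rangle$ and $\Ric(g_0)_\ver=G-S$, where
$$S=1+\frac12\begin{pmatrix}-\sum A_iA_i^T&\Delta A\\\Delta A^T&\sum A_i^TA_i\end{pmatrix}.$$
At each point let $Q^\perp$ be the space of symmetric matrices orthogonal to all the $Q_i$. Let $\cC\subset Q^\perp$ be the convex cone generated by the squares $\zeta\zeta^T$ of the real regular zeros of $Q_1,\dots,Q_K$.

\begin{definition}[Admissibility]
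We say that $A$ is \emph{admissible} if:
\begin{enumerate}
\item[(A1)] $\Ric\gamma=\kappa\gamma+\frac12\langle dA,dA\rangle$;
\item[(A2)] $A$ is free, meaning that its first and second derivatives are linearly independent at every point;
\item[(A3)] $p\ge2K+3$, and $dA(v)$ has rank at least $K+2$ for every non-zero complex tangent vector $v$;
\item[(A4)] $A$ has a $1\times1$ direct summand $f$, and there is a point $x_0$ at which $f$ and $df$ vanish and the trace free part of $\Hess f$ is non-degenerate;
\item[(A5)] at every point, $S$ lies in the interior of $\cC$ relative to $Q^\perp$.
\end{enumerate}
\end{definition}

By the contracted Bianchi identity, (A1) implies $\langle\Delta A,A_i\rangle=0$, which says that $S\in Q^\perp$. Since $\tr S=N$, it also implies that $\Ric(g_0)-g_0=\frac{\tr S}{K-2}\gamma-S$, and so
\begin{equation}\label{eq:macro}
E(g_0)=-\Big(S+\frac{\tr S}{K-2}\,G\Big).
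\end{equation}
An element of $Q^\perp$ is interior to $\cC$ precisely when it is a strictly positive combination of finitely many squares of regular zeros which span $Q^\perp$. Regular zeros persist under perturbation, so this is an open condition jointly in the element and the $Q_i$. Comparing with \eqref{eq:T}, condition (A5) says that $E(g_0)$ is a superposition of bolts on which no force acts.

Sections \ref{sec:many} and \ref{sec:rational} prove the following.

\begin{theorem}[Realisation]\label{thm:real}
If $(Y,\gamma)$ has an admissible map to $\Mat_p(\R)$, then it is a limit of closed Einstein manifolds of dimension $K+2p$.
\end{theorem}

We first show that admissible maps exist.

\begin{lemma}\label{lem:cone}
If (A3) holds, then every positive definite matrix $D$ that is block diagonal with respect to $\R^p\oplus\R^p$ is interior to $\cC$.
\end{lemma}

\begin{proof}
The kernels of the matrices $dA(v)$ sweep out a set of dimension at most $(K-1)+(p-K-2)<p$, and likewise for their transposes. So $(a,0)$ and $(0,b)$ are regular zeros for generic $a$ and $b$. If $D$ is not interior, there is a non-zero $P\in Q^\perp$ with $\tr(PD)\le0$ whose quadratic form is non-negative on all real regular zeros. Its diagonal blocks are then semi-positive, and hence zero. So this quadratic form is odd under $(a,b)\mapsto(a,-b)$, which preserves the set of regular zeros, and it therefore vanishes on that set. By Lemma \ref{lem:quadrics}, $P$ lies in the span of the $Q_i$, a contradiction.
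\end{proof}

\begin{proposition}\label{prop:exist}
Let $Y=B\times F$ be as in Theorem \ref{thm:product}, and $p=(\kappa-1)(K-2)/2$. The metrics on $Y$ having an admissible map to $\Mat_p(\R)$ include a $C^\infty$-open set whose closure contains the product metric $\gamma$.
\end{proposition}

\begin{proof}
We use three facts about a closed $K$-manifold. Every metric is induced by a smooth map to $\R^{K(3K+11)/2}$. Every metric that is $C^\infty$-close to one induced by a free map is induced by a nearby map \cite{Nash}. Finally, there are immersions into $\R^{2K}$ and free maps to $\R^{K(K+5)/2}$ \cite{Gro}.

We first build a map $A''$ with $\frac12\langle dA'',dA''\rangle=\gamma$ as a direct sum of four square blocks. The first has size $3K+1$. Its first $K+2$ rows contain the components of an immersion into $\R^{2K}$, each row shifted one place to the right of the previous one, and its other entries are zero. Its derivative in any non-zero complex direction is in echelon form, so has rank $K+2$. The second block has size $K$, and its entries form a free map. The third is a function as in (A4). Scale these three so that half the tensor they induce is less than $\gamma$, and use Nash's theorem to choose a fourth block making up the difference. For $K\ge30$ it fits into size $\lceil 1.3K\rceil$, so the total size is at most $5.3K+3$.

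Next apply Nash's theorem to the positive tensor $\Ric\gamma_B-\kappa\gamma_B$. Repeating each component $q$ times and dividing by $\sqrt q$, we obtain for large $q$ a diagonal matrix $A'$ of functions on $B$ with
$$\tfrac12\langle dA',dA'\rangle=\Ric\gamma-\kappa\gamma,\qquad |dA'_{aa}|^2\le\tfrac14,\qquad|\Delta A'_{aa}|\le\tfrac14.$$
Its size is independent of $F$, and it is absent when $B$ is a point. Since $p\ge6(K-2)$, there is room for both $A'$ and $A''$ once $\dim F\ge m_0$, and $m_0=30$ suffices when $B$ is a point. Pad $A''$ with zeros to make the total size $p$, and for small $t>0$ set
$$A=A'\oplus tA'',\qquad\gamma_t=(1-t^2/\kappa)\gamma.$$
Then (A1)--(A4) hold on $(Y,\gamma_t)$.

For (A5), write $S=S'\oplus S''$. By Lemma \ref{lem:cone} it is enough to show that $S'-\frac12$ and $S''-\frac12$, each extended by zero, lie in the closure of $\cC$. As $A''$ is homothetic we have $\langle\Delta A'',A_i''\rangle=0$, and hence also $\langle\Delta A',A'_i\rangle=0$. The cone associated to $tA''$ does not depend on $t$ and is contained in $\cC$. By Lemma \ref{lem:cone} and the compactness of $Y$, it contains $S''-\frac12=\frac12+O(t)$ for small $t$.

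For each vector $a$ with entries $\pm1$, the vector $(a/2,(\Delta A')a)$ is a zero of the $Q_i$. It is a limit of regular zeros, as one sees by adding a small regular zero belonging to the block $A''$. The average over $a$ of the squares of these vectors is
$$\begin{pmatrix}1/4&\Delta A'/2\\\Delta A'/2&(\Delta A')^2\end{pmatrix}.$$
Subtracting this from $S'-\frac12$ leaves a semi-positive diagonal matrix, which is in the closure of $\cC$ by Lemma \ref{lem:cone}. This proves (A5).

For a metric near $\gamma_t$, we restore (A1) by perturbing the free block. The remaining conditions persist.
\end{proof}

\subsection{The limiting equation}\label{sec:limit}

Fix an admissible map. By (A5), each point has a neighbourhood on which $S$ is a combination, with smooth positive coefficients, of the squares of smooth fields of regular zeros, these squares spanning $Q^\perp$. The linear map in \eqref{eq:macro} is an automorphism of $Q^\perp$. So a partition of unity gives finitely many smooth measures $\mu_s\ge0$, and fields of regular zeros $\zeta_s$ defined near their supports, with
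$$E(g_0)\,dv_\gamma=\sum_sT_{\zeta_s}(G)\,\mu_s.$$
Furthermore every smooth section of $Q^\perp$ has the form $\sum\tau_sT_{\zeta_s}(G)\,\mu_s/dv_\gamma$ for smooth functions $\tau_s$. Lengthening the $\zeta_s$, we may assume that the density of $\sum\mu_s$ is as small as we wish.

Let $h$ be small in $C^1$. By regularity there is, at each point, a unique small $\zeta'$ in the span of the vectors $Q_i\zeta_s$ such that $\zeta=\zeta_s+\zeta'$ satisfies $d(W_\zeta\circ G_h)=0$ there. Here and below $\zeta$ is held constant when differentiating in $x$. Set $\zeta_s(h,\tau)=(1+\tau_s)(\zeta_s+\zeta')$, and define
$$T(h,\tau)\,dv_{\gamma_h}=\sum_sT_{\zeta_s(h,\tau)}(G_h)\,\mu_s,\qquad\Psi(h,\tau)=\Phi(h)-T(h,\tau).$$
Then $\Psi(0,0)=0$, and $T$ involves only one derivative of $h$. A vertical tensor is divergence free if and only if it is pointwise orthogonal to the derivatives of the vertical metric. So $T(h,\tau)$ is divergence free for $g_h$, by \eqref{eq:W}.

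\begin{lemma}\label{lem:onto}
There is a finite dimensional space of smooth $\tau$ for which $D\Psi(0,0)$ is surjective.
\end{lemma}

\begin{proof}
The derivative in $h$ is elliptic. It is therefore enough to show that a smooth tensor $k$ orthogonal to $D\Psi(h,\tau)$ for all smooth $(h,\tau)$ is zero. Write $D\Psi=\mathcal R+\delta^*\delta$, where $\mathcal R$ is the linearisation of $E-T$. Since $E-T$ is divergence free and vanishes at the origin, $\mathcal R$ takes values in divergence free tensors.

Varying $\tau$ shows that $k$ is orthogonal to all sections of $Q^\perp$, that is, to all vertical divergence free tensors. Thus $k=k_0+L_Xg_0$ with $k_0$ horizontal and $X$ smooth. For any vector field $V$, the tensor $\mathcal R(\delta^*V,0)$ is vertical, because $E(g_0)$ is, and so it is orthogonal to $k$. Hence $\int\langle k,\delta^*\delta\delta^*V\rangle=0$. Taking $V=\delta k$ gives $\delta^*\delta k=0$, and so $\delta k=0$.

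It follows that $k$, and hence $k_0$, is orthogonal to the image of $\mathcal R$. As $T$ is vertical, $\int\langle k_0,E'h\rangle=0$ for all $h$. Take $h$ to be induced by a variation $\dot A$ of $A$. With $k_1=k_0-\frac12(\tr k_0)\gamma$, this says that $\int k_1^{ij}\langle A_i,\dot A_j\rangle=0$ for all $\dot A$, so
$$k_1^{ij}\nabla_i\nabla_jA+(\dv k_1)^jA_j=0.$$
By freeness $k_1=0$, and so $k_0=0$. Then $k$ is a divergence free Lie derivative, and so vanishes.
\end{proof}

From now on we restrict $(h,\tau)$ to the $L^2$-orthogonal complement of the kernel. Then $D\Psi(0,0)$ is invertible both from $C^{1,\alpha}$ to $C^{-1,\alpha}$ and from $C^{2,\alpha}$ to $C^{0,\alpha}$. Its inverse is thus bounded from $\|\cdot\|_\ell'$ to $\|\cdot\|_\ell$, independently of $\ell$.

\section{Einstein metrics with many bolts}\label{sec:many}

\subsection{Generic points and Jacobi fields}

We begin with the two properties that will later allow us to move the labels. Let $g=\gamma+G$ be an Einstein metric on a labelled manifold with non-empty boundary. A \emph{Jacobi field} is a smooth solution of $E'k=0$, and it is \emph{trivial} if it is a Lie derivative of $g$. Let $J$ be the trace free part of the matrix valued one-form $G^{-1}dG$, and for $\zeta\in\C^N$ let $C(\zeta)$ be the Hessian of the function $\Gamma(\zeta,\zeta)$.

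\begin{definition}
We say that $g$ is \emph{unobstructed} if every Jacobi field orthogonal to the image of $\partial_\xi E$ is trivial. An interior point is \emph{generic} if the following hold there:
\begin{enumerate}
\item[(G1)] every non-trivial complex combination of $\Gamma,\partial_1\Gamma,\dots,\partial_K\Gamma$ has rank at least $2K+3$, and $\partial_1\Gamma,\dots,\partial_K\Gamma$ have a real regular zero;
\item[(G2)] $\det C$ does not vanish identically on the complex zero set of $\Gamma,\partial_1\Gamma,\dots,\partial_K\Gamma$;
\item[(G3)] if $b^{ij}\nabla_iJ_j+v^jJ_j=0$ with $b$ symmetric and trace free, then $b=0$ and $v=0$.
\end{enumerate}
\end{definition}

Genericity is an open condition on the $1$-jet of $\gamma$ and the $2$-jet of $G$. For (G2) this is because, by Lemma \ref{lem:quadrics}, it can be tested at a regular zero. A metric with a generic point has no non-zero horizontal Killing fields, even locally. Indeed such a field annihilates $G$, and by analyticity $dG$ is injective on a dense set.

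\begin{lemma}\label{lem:rigid}
Let $k$ be a Jacobi field. If $k_\ver$ lies in the span of $G,\partial_1G,\dots,\partial_KG$ on a non-empty open set of generic points, then $k$ is trivial.
\end{lemma}

\begin{proof}
Subtracting a Lie derivative, we may assume $\delta k=0$, so that $k$ is analytic. On the open set there is a vector field $X$ such that $k-L_Xg=\dot\gamma+aG$ for a function $a$. This variation fixes $J$, and changes $\varphi$ by $\dot\varphi=Na/2$. From \eqref{eq:ricci}, an Einstein metric satisfies
$$\dv_\gamma(e^\varphi J)=0,\qquad\Ric\big(e^{\frac{2\varphi}{K-2}}\gamma\big)=\tfrac14\tr(J\otimes J)+\big(\tfrac1N+\tfrac1{K-2}\big)d\varphi^2+\kappa\gamma.$$
The linearisation of the first equation is $\nabla_i(e^\varphi b^{ij}J_j)=0$, where $b=(\dot\varphi+\frac12\tr\dot\gamma)\gamma-\dot\gamma$. By (G3) and the first equation itself, $b$ is locally a constant multiple of $\gamma$. So $\dot\gamma$ is a multiple of $\gamma$, and $e^{2\varphi/(K-2)}\gamma$ varies by a constant factor. The second equation now shows that $\dot\gamma$ is a multiple of the symmetric product of $d\varphi$ and $d\dot\varphi$, which has rank at most two. Hence $\dot\gamma=0$, and $a$ is locally constant.

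Locally, then, $k=L_{\tilde X}g$ for the non-invariant vector field $\tilde X=X+\frac a2\sum\theta^i\partial/\partial\theta^i$. The equation $L_{\tilde X}g=k$ prolongs to a linear system with analytic coefficients which prescribes all first derivatives of $(\tilde X,\nabla\tilde X)$. So, as for Killing fields \cite{Nom}, a local solution continues along every path. The continuation over $\mathring\Sigma$ keeps the same form, and is single valued since there are no local horizontal Killing fields. It also extends over each bolt chart, as these are simply connected. In particular $\tilde X$ is invariant under translation by a label, which forces $a=0$. Thus $k=L_Xg$ globally.
\end{proof}

\subsection{The construction}

\begin{proposition}\label{prop:many}
If $(Y,\gamma)$ has an admissible map, then it is a limit of quotients of Einstein metrics on labelled manifolds, each of which is unobstructed and has a generic point.
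\end{proposition}

\begin{proof}
In order to control second derivatives at the point $x_0$ of (A4), we place no bolts near it. In normal coordinates at $x_0$, let $\chi_\rho$ be the dilates of a radial function, vanishing on $B_\rho$ and equal to one outside $B_{2\rho}$. Put $\Psi_\rho=\Phi-\chi_\rho T$.

\emph{Step 1: the equation $\Psi_\rho=0$.} For $\ell\le\rho$, the map $\Psi_\rho-\Psi$ and its first two derivatives are $O(\rho^{1-\alpha})$ from $\|\cdot\|_\ell$ to $\|\cdot\|'_\ell$. Taking $\ell=\rho$, Lemma \ref{lem:onto} gives for small $\rho$ a zero $(h_\rho,\tau_\rho)$ of $\Psi_\rho$ with
$$\|h_\rho\|_{C^{1,\alpha}}+|\tau_\rho|\le C\rho^{1-\alpha},\qquad\|h_\rho\|_{C^{2,\alpha}}\le C\rho^{-\alpha}.$$
We claim that the trace free Hessian at $x_0$ of each vertical component of $h_\rho$ tends to zero. These bounds show that
$$D\Phi(0)h_\rho=(\chi_\rho-1)E(g_0)+O(\rho^{1-2\alpha})\quad\text{in }C^{0,\alpha}.$$
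Let $L_0$ be the principal part of $D\Phi(0)$, frozen at $x_0$. Let $v_\rho(x)=\rho^2v_1(x/\rho)$ be the decaying solution on $\R^K$ of $L_0v_\rho=(\chi_\rho-1)E(g_0)(x_0)$. Then $|\nabla^jv_\rho|\le C_j\rho^K(\rho+r)^{2-K-j}$, and so $D\Phi(0)(h_\rho-v_\rho)\to0$ in $C^{0,\alpha}$ on a fixed ball. By the interior Schauder estimates, $h_\rho-v_\rho\to0$ in $C^2$ near $x_0$. The vertical components of $v_\rho$ are radial by $O(K)$-equivariance, and the claim follows.

\emph{Step 2: replacing the source by bolts.} Fix $\rho$ and let $\ell\to0$. As the density of $\sum\mu_s$ is small, we can choose a $4\ell$-separated set of points $x_j$, each assigned an index $s(j)$ and lying in the support of $\chi_\rho\mu_{s(j)}$, such that the measure with mass $\ell^K$ at each point of index $s$ converges weakly to $\chi_\rho\mu_s$.

Apply Proposition \ref{prop:insert} at every $x_j$. By (ii), (iii) and the regularity of $\zeta_s$, there is a unique vector $\zeta_j(h,\tau)=(1+\tau_s)(\zeta_s+\zeta')$, with $\zeta'$ small and in the span of the $Q_i\zeta_s$ at $x_j$, for which the force vanishes exactly. Its first two derivatives are bounded, and it differs from $\zeta_s(h,\tau)(x_j)$ by $o(1)$, uniformly in $j$ and $(h,\tau)$. With this choice put
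$$\Psi_{\rho,\ell}(h,\tau)=\Phi(h)-\sum_j\sigma_j.$$
The $\sigma_j$ have disjoint supports. So by (i) their sum is bounded in $C^0$, and $\ell$ times its $C^{0,\alpha}$ norm tends to zero. Also by (i), it converges weakly to $\chi_\rho T(h,\tau)$. This convergence is uniform in $(h,\tau)$, because the $1$-jets of the tensors $h$ are equicontinuous. Since $L^\infty$ embeds compactly in $C^{-1,\alpha}$,
$$\|\Psi_{\rho,\ell}(h,\tau)-\Psi_\rho(h,\tau)\|'_\ell\to0$$
uniformly on a $\|\cdot\|_\ell$-ball of fixed radius. The second derivatives are bounded by (iii), so the first derivative of the difference tends to zero as well. Hence $\Psi_{\rho,\ell}$ has a zero $(h,\tau)$ with invertible derivative, and $\|h-h_\rho\|_\ell\to0$. By Remark \ref{rmk:orth}, the resulting metric $g_{\rho,\ell}$ is Einstein.

\emph{Step 3: convergence.} Let $\rho\to0$, with $\ell$ sufficiently small in terms of $\rho$. By (iv), outside the balls $B_{L\varepsilon}(x_j)$ the metric $g_{\rho,\ell}$ is within $CL^{2-K}+o(1)$ of $g_0$. In either quotient these balls have diameter $O(L\varepsilon)$ and total measure $o(1)$. A path travels a distance at least $\ell$ between two of them, and $\varepsilon/\ell\to0$, so rerouting it through the balls changes its length by a factor $1+o(1)$ and an additive $o(1)$. As $L$ is arbitrary, the quotients converge to $(Y,\gamma)$.

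\emph{Step 4: the point $x_0$ is generic.} On $B_{\rho/2}$ we have $g_{\rho,\ell}=g_0+h$, and both $h$ and $h_\rho$ solve the elliptic equation $\Phi=0$. So $h\to h_\rho$ in $C^2$ near $x_0$ as $\ell\to0$. By Step 1, along our sequence the $1$-jet of the metric and the trace free Hessian of its vertical part converge at $x_0$ to those of $g_0$. The Laplacian of the vertical part converges too, since by \eqref{eq:ricci} an Einstein metric satisfies
\begin{equation}\label{eq:laplace}
\Delta G=\sum\nabla_iG\,G^{-1}\nabla_iG-\nabla_{\nabla\varphi}G-2G.
\end{equation}
It is enough to check that the limiting jet is generic.

A complex combination of $G$ and the $Q_i$ has rank at least $p$ if it involves $G$, and otherwise has rank at least $2K+4$ unless it is trivial. With (A5) this gives (G1). Condition (G3) involves only the $1$-jet and the trace free Hessian, so can be checked for $g_0$. There the upper right blocks of $UJ_jU^{-1}$ and $U(\nabla_iJ_j)U^{-1}$ are $A_j$ and $\nabla_i\nabla_jA$, so it follows from freeness. For (G2), take $\zeta=(1,\sqrt{-1})$ in the plane belonging to the summand $f$. For $g_0$ we have $G(\zeta,\zeta)=2\sqrt{-1}f-f^2$, and $dG(\zeta,\cdot)=0$ at $x_0$. So $\zeta$ lies in the required zero set. For the limiting jet $C(\zeta)$ is trace free by \eqref{eq:laplace}, and so equals the trace free part of $2\sqrt{-1}\Hess f$, which is non-degenerate.

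\emph{Step 5: the metric $g=g_{\rho,\ell}$ is unobstructed.} Let $v$ be a smooth vertical tensor, supported in a small neighbourhood of $x_0$ consisting of generic points, and pointwise orthogonal to the derivatives of the vertical part of $g$. Let $v(h)$ be its pointwise $G_h$-orthogonal projection away from the derivatives of $G_h$. This is divergence free for $g_h$. The implicit function theorem solves $\Psi_{\rho,\ell}(h,\tau)=tv(h)$ for small $t$. By Remark \ref{rmk:orth} we obtain a smooth path of $C^{2,\alpha}$ metrics through $g$, with varying labels, along which $E=tv(h)$. Differentiating at $t=0$,
$$E'\dot g+\partial_\xi E\,\dot\xi=v.$$
So a Jacobi field $k$ orthogonal to the image of $\partial_\xi E$ is orthogonal to every such $v$. Near $x_0$, then, $k_\ver$ lies in the span of the derivatives of the vertical part of $g$, and $k$ is trivial by Lemma \ref{lem:rigid}.
\end{proof}

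\section{Rational labels}\label{sec:rational}

\subsection{Removing the degeneracy}

If the metrics of Proposition \ref{prop:many} have non-trivial Jacobi fields, then the labels of nearby Einstein metrics could be confined to a hypersurface containing no rational point. We now show that finitely many more bolts remove this possibility.

\begin{proposition}\label{prop:open}
Let $g$ be an unobstructed Einstein metric with a generic point. Then there is a labelled manifold which carries an Einstein metric for every choice of labels in a non-empty open set. These metrics have uniformly bounded vertical parts, and their quotients can be taken as close as we wish to that of $g$.
\end{proposition}

\begin{proof}
\emph{Step 1: we may assume that all Jacobi fields are integrable.} Take $g_0=g$, and regard $\Phi$ as a function of $h$ and the labels $\xi$. Its two terms are orthogonal and there are no Killing fields, so its zeros are the Einstein metrics with $\delta_gh=0$. The cokernel of its derivative in $h$ is the space of divergence free Jacobi fields. Unobstructedness therefore says that its full derivative is surjective, so its zero set is a finite dimensional manifold near $g$. At a point $g'$ of this manifold, the kernel of the derivative of the projection to the labels consists of the Jacobi fields $k$ of $g'$ with $\delta_gk=0$. As $\delta_g\delta^*_{g'}$ is invertible, these represent all Jacobi fields of $g'$ modulo trivial ones.

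Move to a nearby point around which the projection has constant rank. Both hypotheses on $g$ persist. We then have a smooth family $g_y=\gamma_y+G_y$ of Einstein metrics with fixed labels $\xi$, for $y$ near $0\in\R^m$, such that for each $y$ the tensors $\partial g_y/\partial y^a$ form a basis of the Jacobi fields modulo trivial ones. If $m=0$ the projection is a local diffeomorphism and we are done, so suppose $m>0$.

For a variation $\dot\xi$ of the labels, define a one-form near $0\in\R^m$ by
$$\beta_{\dot\xi}(v)=\int\langle\partial_\xi E(g_y)\dot\xi,\partial_vg_y\rangle dv_{g_y}.$$
By unobstructedness $\dot\xi\mapsto\beta_{\dot\xi}|_{y=0}$ is surjective, and we fix a right inverse.

\emph{Step 2: choosing the new bolts.} We claim that there are distinct interior points $x_j$, non-zero vectors $\zeta_j$ and a variation $\dot\xi$ such that the system
\begin{equation}\label{eq:reduced}
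\beta_{\dot\xi}+\sum_jd_yW_{\zeta_j}(G_y(x'_j))=0,\qquad d_{x_j'}W_{\zeta_j}(G_y(x'_j))=0,
\end{equation}
in the unknowns $(y,x_j')$, has a non-degenerate zero at $(0,x_j)$.

Fix a ball of generic points. Consider pairs $(x,\zeta)$ with $x$ in this ball and $\zeta$ a real regular zero of the $\partial_i\Gamma(x)$ such that $\det C(\zeta)\ne0$. Then $x$ is a non-degenerate critical point of $W_\zeta\circ G_y$ at $y=0$. It persists for small $y$, and we let $\Omega(y)$ be the critical value. Use the right inverse to choose $\dot\xi$ so that $\beta_{\dot\xi}+d\Omega$ vanishes at $0$, and let $\mathcal H_{x,\zeta}$ be the derivative of this one-form at $0$. It is a bilinear form on $\R^m$, and
$$\mathcal H_{x,\zeta}(v,v')=\partial_v\partial_{v'}\Omega+\partial_{v''}\Omega,$$
where $v''$ depends on $(v,v')$ but not on $(x,\zeta)$.

Suppose the span of the $\mathcal H_{x,\zeta}$ contains no non-degenerate form. Take an element of maximal rank, and non-zero vectors $v,v'$ in its left and right kernels. Then $\mathcal H_{x,\zeta}(v,v')=0$ for all $(x,\zeta)$, as otherwise adding a small multiple of $\mathcal H_{x,\zeta}$ would raise the rank. Now $\Omega$ is a constant multiple of $w^{(K-2)/2}$, where $w(y)$ is the critical value of $\Gamma_y(\zeta,\zeta)$. Writing $V=\partial_v\Gamma_y$ and $V'=\partial_{v'}\Gamma_y$, and evaluating all quadratic forms at $\zeta$, we have
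$$\partial_vw=V,\qquad\partial_{v'}w=V',\qquad\partial_v\partial_{v'}w=\partial_v\partial_{v'}\Gamma_y-C^{-1}(d_xV,d_xV').$$
So our identity reads
$$\tfrac{K-4}2\,VV'+\Gamma\cdot\big(\partial_v\partial_{v'}\Gamma_y+\partial_{v''}\Gamma_y-C^{-1}(d_xV,d_xV')\big)=0.$$
Fix $x$ and multiply by $(\det C)^2$. The result is a polynomial in $\zeta$ vanishing at all real regular zeros of the $\partial_i\Gamma$. By (G1) and Lemma \ref{lem:quadrics}, it follows that $(\det C)^2VV'$ lies in the prime ideal $(\Gamma,\partial_1\Gamma,\dots,\partial_K\Gamma)$. By (G2), so does $V$ or $V'$. Thus at each point of the ball, one of $V$ and $V'$ is in the span of $\Gamma$ and the $\partial_i\Gamma$. These are closed conditions on $x$, so one of them holds on an open set. By Lemma \ref{lem:rigid}, $\partial_vg_y$ or $\partial_{v'}g_y$ is trivial, which is a contradiction.

The non-degenerate forms are therefore dense in the span, so some positive combination of finitely many $\mathcal H_{x_j,\zeta_j}$ is non-degenerate. We absorb the coefficients by rescaling the $\zeta_j$. As the $\zeta_j$ are regular zeros, we can perturb the pairs to make the $x_j$ distinct. Let $\dot\xi$ be the sum of the corresponding variations. Eliminating the $x_j'$ from \eqref{eq:reduced} leaves an equation in $y$ with derivative $\sum\mathcal H_{x_j,\zeta_j}$, proving the claim.

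\emph{Step 3: gluing.} Let $(\dot\xi,\zeta_j)$ now vary in a small neighbourhood of the values just found. Choose a smooth family of diffeomorphisms, supported near the $x_j$, taking $x_j$ to $x_j'$, and let $g_{y,x'}$ be the pullback of $g_y$. Let $\cJ$ be the kernel of $\cL=E'+\delta^*\delta$ at $g_{y,x'}$, which has constant dimension $m$. As the background $g_0$ take $g_{y,x'}$ with its labels changed to $\xi+\ell^K\dot\xi$, and insert bolts at the $x_j$ with labels $\varepsilon\zeta_j$.

There are now only finitely many $\sigma_j$, so their sum and its derivative tend to zero in $\|\cdot\|'_\ell$. Hence there is a unique small $h\perp\cJ$ with
$$\Theta:=\Phi(h)-\sum\sigma_j\in\cJ.$$
It is continuous in $(y,x')$, and $\|h\|_\ell\to0$. We have
$$\Phi(h)=\ell^K\partial_\xi E\,\dot\xi+\cL h+\mathcal Q(h)+O(\ell^{2K}),$$
where, on writing the second order terms in divergence form,
$$\|\mathcal Q(h)\|_{H^{-1}}\le o(1)\|h\|_{H^1},\qquad\Big|\int\langle\mathcal Q(h),k\rangle\Big|\le C\big(\ell^K+\|h\|_{H^1}\big)\|h\|_{H^1}$$
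for $k\in\cJ$ of unit norm. The Sobolev inequality in dimension $K$ gives $\|\sigma_j\|_{H^{-1}}\le C\ell^{1+K/2}$, and so $\|h\|_{H^1}\le C\ell^{1+K/2}$. Therefore, by Proposition \ref{prop:insert},
\begin{align*}
\ell^{-K}\int\langle\Theta,k\rangle&=\int\langle\partial_\xi E\,\dot\xi,k\rangle+\sum_jDW_{\zeta_j}(G_{y,x'}(x_j))\,k_\ver(x_j)+o(1),\\
\cF(x_j)&=d(W_{\zeta_j}\circ G_{y,x'})(x_j)+o(1),
\end{align*}
uniformly in all the parameters.

Let $k$ run through the divergence free representatives of the pullbacks of the $\partial g_y/\partial y^a$. Changing $k$ by a Lie derivative changes the main term of the first line by a combination of the main terms of the second. So the limit of $(\ell^{-K}\Theta,\cF)$ is obtained from \eqref{eq:reduced} by an invertible triangular transformation. By Step 2 and degree theory, for each sufficiently small $\ell$ and \emph{every} $(\dot\xi,\zeta_j)$ in a fixed open set, there is a $(y,x')$ at which $\Theta$ and all the forces vanish. By Remark \ref{rmk:orth} the resulting metric is Einstein.

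For fixed $\ell$, the labels $(\xi+\ell^K\dot\xi,\varepsilon\zeta_j)$ fill an open set. Shrinking the neighbourhood and $\ell$ makes $(y,x')$ as close to $(0,x_j)$ as we wish, and the remaining assertions follow from Proposition \ref{prop:insert} (iv).
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorems \ref{thm:real} and \ref{thm:product}]
Theorem \ref{thm:real} follows by applying in turn Proposition \ref{prop:many}, Proposition \ref{prop:open} and Lemma \ref{lem:close}. Combining it with Proposition \ref{prop:exist} gives Theorem \ref{thm:product}, as $K+2p=\kappa(K-2)+2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A limit of limits is a limit, so after a slight rescaling we may assume that $\Ric>13$ on $B$. First apply Theorem \ref{thm:product} to a point and the round sphere $S^{30}$ with $\Ric=\kappa$. This sphere has diameter $\pi\sqrt{29/\kappa}$, and is a limit of Einstein manifolds of dimension $28\kappa+2$. Letting $\kappa\to\infty$ and rescaling by a fixed factor, we obtain closed manifolds $F_i$ with
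$$\Ric=13,\qquad\dim F_i\to\infty,\qquad\operatorname{diam}F_i\to0.$$
Now apply Theorem \ref{thm:product} to $B$ and $F_i$, with $\kappa=13$. For large $i$ the product $B\times F_i$ is a limit of closed manifolds with $\Ric=g$, and $B\times F_i$ converges to $B$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:weighted}]
As in \cite{Lot03}, give $B\times S^q$ the metric $\gamma_B+t^2e^{-2f/q}g_{S^q}$. Its horizontal Ricci curvature is $\Ric+\Hess f-df^2/q$, and its vertical Ricci curvature tends to infinity as $t\to0$. Take $q$ large and then $t$ small, and rescale by a factor close to one. This gives manifolds with $\Ric\ge13$ converging to the weighted manifold, and Theorem \ref{thm:main} applies to each of them.
\end{proof}

\begin{remark}[The constant]
We have not tried to optimise the number $13$. Our method needs $N\geq K$ in order to cancel the forces, and $\kappa=1+N/(K-2)$, so it cannot give a constant below $2$. We do not know whether Theorem \ref{thm:main} holds under the hypothesis $\Ric\ge1$.
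\end{remark}

\end{document}
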